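# IRRELEVANT VARIABLES AND DIMENSION-FREE STABILITY OF THE GAUSSIAN PRÉKOPA–LEINDLER INEQUALITY

Claude

*Autonomous unpublished manuscript*

We prove an $L^1$ stability theorem for the Prékopa–Leindler inequality in Gauss space, with a constant that does not depend on the dimension. Two functions with values in $[0,1]$ and equal integrals, one of them quasi-concave, are within $C(\varepsilon\log(e/\varepsilon))^{1/3}$ of each other when their deficit is $\varepsilon$. The exponent $1/3$ cannot be improved. As a consequence we settle, with the optimal exponent, the conjecture of De, Nadimpalli and Servedio that a direction of small convex influence is almost irrelevant to a symmetric convex set. The proof gives each facet of a polytope its own bandwidth, and chooses these bandwidths by a variational condition that resembles the derivative thresholding rule of the rodeo of Lafferty and Wasserman.

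**1. Introduction.** Stability estimates for geometric inequalities usually deteriorate as the dimension grows, which limits their use in high-dimensional statistics. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$, and let $f,g,H$ be nonnegative functions with

$$H\Big(\frac{x+y}{2}\Big)\ge\sqrt{f(x)g(y)}\qquad\text{for all }x,y. \tag{1.1}$$

If $\int f\,d\gamma=\int g\,d\gamma=a$, the Prékopa–Leindler inequality states that $\int H\,d\gamma\ge a$. Equality forces $f=g$ almost everywhere (Dubuc [7]). We ask whether near equality forces $f$ and $g$ to be close in $L^1(\gamma)$, uniformly in $d$.

The question arises in variable selection. The rodeo of Lafferty and Wasserman [15] discards a variable when the derivative of a smoother with respect to its bandwidth is small. For the indicator of a symmetric convex set $K$, smoothed at the origin with a Gaussian kernel, the derivative in direction $v$ is, up to sign,

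$$Z_v=\mathbb E\big[\mathbf 1_K(X)(1-\langle X,v\rangle^2)\big],\qquad X\sim\gamma. \tag{1.2}$$

De, Nadimpalli and Servedio [6] call $Z_v/\sqrt2$ the *convex influence* of $v$. It is nonnegative, and it vanishes exactly when $K$ does not depend on $v$. They conjecture a robust version: if $Z_v\le\varepsilon$, then $K$ is within Gaussian measure $\tau(\varepsilon)$ of a symmetric convex set that does not depend on $v$, where $\tau(\varepsilon)\to0$ and $\tau$ is independent of $d$. They note that natural approaches lead to open questions about dimension-free stability of the Ehrhard–Borell inequality.

There is a large literature on stability. For the Brunn–Minkowski inequality see Figalli, Maggi and Pratelli [11]. For the Prékopa–Leindler inequality see Ball and Böröczky [1], Böröczky and De [3], and Böröczky, Figalli and Ramos [4]; Figalli, van Hintum and Tiba [12] obtain the sharp exponent $1/2$. The constants in these $L^1$ results depend on the dimension. Better dependence is available in transport distances, as in Eldan and Klartag [9] and Courtade and Fathi [5]. Dimension-free results for the Gaussian isoperimetric inequality, beginning with Mossel and Neeman [18], compare a set with a half-space, whereas here the extremal sets are arbitrary convex sets. On the algorithmic side, Vempala [21] uses the second moments (1.2) to find the relevant subspace of a convex concept.

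In this paper we answer the stability question for bounded functions, when one of them is quasi-concave, and we prove the conjecture of [6] with

$$\tau(\varepsilon)=C\big(\varepsilon\log(e/\varepsilon)\big)^{1/3}.$$

Both results are optimal up to the logarithm. To our knowledge, no dimension-free bound was known in either problem.

Our coupling of $f$ and $g$ comes from the stochastic proofs of Borell [2] and Lehec [17], and uses the drift of Föllmer [13]. Eldan and Mikulincer [10] similarly bound a difference of drifts by a deficit. The new steps are to extrapolate the coupling far beyond its endpoints, and to measure the extrapolated point against an enlargement selected by derivative thresholding. That enlargement is obtained by the variational method familiar from Minkowski problems; see Huang, Xi and Zhao [14] for the Gaussian case.

Section 2 explains the idea, and Section 3 defines the bandwidth derivatives. Section 4 gives examples that limit what can be true. The results are stated in Section 5, extended in Section 6 and proved in Section 7.

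**2. The main idea.** Let $f$ and $g$ be indicators of convex sets $A$ and $B$. A small deficit yields random points $X\in A$ and $Y\in B$, with the conditional Gaussian laws, such that $|X-Y|$ is small. This does not show that $X\in B$. A convex set can have Gaussian surface area of order $d^{1/4}$ (Nazarov [19]), so a very small displacement can carry much of the mass across its boundary.

The coupling has a further property. Even for large $\lambda$, the point

$$X+\lambda(X-Y) \tag{2.1}$$

has a controlled density with respect to $\gamma$, outside an event of small probability. It therefore lies in any prescribed set $B'$ of nearly full measure. If $B'$ is convex, then $X$ lies only a fraction $1/(1+\lambda)$ of the way from $B$ to $B'$. So we need a convex set $B'$ that contains almost everything, while the first part of the path from $B$ to $B'$ gains little measure.

Different parts of the boundary have different natural scales, as different variables do in the rodeo. Write a polytope as $B=\{x:\langle x,\nu_i\rangle\le b_i,\ i\le N\}$, give each facet a bandwidth $h_i\ge0$, and put

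$$B(h)=\{x:\langle x,\nu_i\rangle\le b_i+h_i,\ i\le N\},\qquad G(h)=\gamma(B(h)). \tag{2.2}$$

We stop each bandwidth where its derivative reaches a threshold, a condition that resembles the stopping rule of [15]:

$$\frac{\partial G}{\partial h_i}(h^\star)=e^{-1}\,\frac{\partial G}{\partial h_i}(0),\qquad i=1,\dots,N. \tag{2.3}$$

We then recover the missing mass by integrating the derivatives along the path $t\mapsto th^\star$. Each derivative is log-concave on this path, so it decays exponentially beyond $t=1$. The resulting bounds involve neither $N$ nor $d$.

**3. Bandwidth derivatives under Gaussian design.** Call $m:\mathbb R^d\to[0,1]$ *quasi-concave* if every set $\{m\ge\ell\}$ is convex. Indicators of convex sets and log-concave functions are examples. All functions and sets are taken to be Borel.

Let $E$ be a subspace of dimension $k$, and let $X_E$ be the projection of $X\sim\gamma$ on $E$. Smooth $m$ at the origin with bandwidth $h$ in $E$ and bandwidth one in $E^\perp$, and define

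$$Z_E(m)=-\frac{\partial}{\partial h}\,\mathbb E\,m(hX_E+X_{E^\perp})\Big|_{h=1}=\mathbb E\big[m(X)(k-|X_E|^2)\big]. \tag{3.1}$$

This is linear in $m$ and additive over orthogonal subspaces. It vanishes if $m$ does not depend on $X_E$. We write $Z_E(K)$ when $m=\mathbf 1_K$, and $Z_j$ when $E$ is the $j$th coordinate axis.

Given independent observations $(X_i,Y_i)$, $i\le n$, with $X_i\sim\gamma$, $Y_i\in[0,1]$ and $\mathbb E(Y_i\mid X_i)=m(X_i)$, a single thresholding step selects the variables

$$\widehat R=\{j:\widehat Z_j>\theta\},\qquad \widehat Z_j=\frac1n\sum_{i=1}^nY_i(1-X_{ij}^2). \tag{3.2}$$

**4. Examples.** Let $\varphi$ and $\Phi$ be the standard normal density and distribution function.

4.1. *Two short intervals.* In one dimension, let $f$, $g$ and $H$ be the indicators of $[0,w]$, $[-w,0]$ and $[-w/2,w/2]$. As $w\to0$,

$$\int H\,d\gamma-a\sim\varphi(0)w^3/8,\qquad \int|f-g|\,d\gamma\sim2\varphi(0)w.$$

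Thus the distance can be of the order of the cube root of the deficit.

4.2. *A tilted slab.* Let $K=\{(y,z)\in\mathbb R^2:|z-wy|\le w\}$ with $0<w\le1$, and let $E$ be the $y$-axis. This slab has half-width $\beta=w/\sqrt{1+w^2}$, and

$$Z_E(K)=2\beta\varphi(\beta)\,\frac{w^2}{1+w^2}\le w^3.$$

Given $z$, the probability of $K$ is at most $2\Phi(1)-1<0.7$. Hence every set that depends only on $z$ differs from $K$ in measure at least $\frac37\gamma(K)$, which is of order $w$. In the conjecture of [6], therefore, $\tau(\varepsilon)$ must be at least of order $\varepsilon^{1/3}$.

4.3. *Two balls.* Ehrhard's inequality [8] says that $\Phi^{-1}\circ\gamma$ is concave under Minkowski combination of convex sets. The centered ball of radius $\sqrt d+s$ has measure tending to $\Phi(\sqrt2s)$. The balls with $s=0$ and $s=1$ thus give asymptotic equality, although they are close neither to each other nor to half-spaces. So dimension-free stability fails for Ehrhard's inequality when the measures differ. For the midpoint of two sets of equal measure, that inequality coincides with the one studied here.

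**5. Stability and its consequences.** Throughout, $C$ denotes a universal constant, and

$$\omega(\varepsilon)=\big(\varepsilon\log(e/\varepsilon)\big)^{1/3}\quad\text{for }0<\varepsilon\le1.$$

We set $\omega(0)=0$ and $\omega(\varepsilon)=1$ for $\varepsilon>1$. This function is continuous, nondecreasing and concave.

THEOREM 5.1. *Let $f,g:\mathbb R^d\to[0,1]$ satisfy $\int f\,d\gamma=\int g\,d\gamma=a$, and let $g$ be quasi-concave. If $H$ satisfies* (1.1) *and $\int H\,d\gamma\le a+\varepsilon$, then*

$$\int|f-g|\,d\gamma\le C\,\omega(\varepsilon). \tag{5.1}$$

In particular, if $A$ and $B$ have equal measure and $B$ is convex, then $\gamma(A\triangle B)\le C\omega\big(\gamma(\frac{A+B}{2})-\gamma(A)\big)$. No symmetry is assumed.

The next theorem, for $\dim E=1$, is the conjecture of [6]. It holds for subspaces of any dimension.

THEOREM 5.2. *Let $K\subset\mathbb R^d$ be symmetric and convex, and let $E$ be a subspace. There is a symmetric convex set $L$, possibly empty, that is invariant under translation by $E$ and satisfies*

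$$\gamma(K\triangle L)\le C\,\omega(Z_E(K)). \tag{5.2}$$

By Sections 4.1 and 4.2, the exponent $1/3$ is optimal in both theorems.

COROLLARY 5.3. *Let $m:\mathbb R^d\to[0,1]$ be even and quasi-concave.*

1. *For every subspace $E$,*
$$\mathbb E\big|m(X)-\mathbb E(m(X)\mid X_{E^\perp})\big|\le C\,\omega(Z_E(m)). \tag{5.3}$$

2. *Suppose that $m$ depends only on a set $R$ of $r$ coordinates. Let $0<\alpha<1$ and $n\ge\log(2d/\alpha)$, and use $\theta=C_0\sqrt{\log(2d/\alpha)/n}$ in* (3.2), *where $C_0$ is a large universal constant. With probability at least $1-\alpha$, we have $\widehat R\subset R$ and*
$$\mathbb E_X\big|m(X)-\mathbb E(m(X)\mid X_{\widehat R})\big|\le C\,\omega(r\theta),$$
*where $X\sim\gamma$ is independent of the data.*

The second part requires neither smoothness nor a lower bound on the strength of the relevant variables.

**6. Extensions and variations.**

6.1. *Other weights and unequal integrals.* Suppose that (1.1) is replaced by $H((1-s)x+sy)\ge f(x)^{1-s}g(y)^s$, where $0<s<1$. Then (5.1) holds with $\varepsilon/(4s(1-s))$ in place of $\varepsilon$; only (7.5) below changes. If $f$ and $g$ have different positive integrals, one first multiplies the function with the larger integral by their ratio, and rescales $H$ accordingly.

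6.2. *Splitting in total variation.* Let $m$ be even and log-concave with values in $[0,1]$, and let $a=\int m\,d\gamma>0$. Suppose that the probability measure $m\gamma/a$ has variance $1-\tau$ in a unit direction $v$. Then $Z_v=a\tau$. By (5.3), the measure is within $C\omega(a\tau)/a$ in total variation of a product with a standard Gaussian factor along $v$. Courtade and Fathi [5] prove a splitting theorem for general uniformly log-concave measures, in Wasserstein distance.

6.3. *Remaining questions.* We do not know whether the logarithm in $\omega$ is needed. The examples showing that $1/3$ is optimal have $a\to0$. For fixed $a$, a dimension-free bound with exponent $1/2$ may hold, but we have not proved it.

**7. Proofs of technical results.** We use Prékopa's theorem [20] that marginals of log-concave functions are log-concave. We start with three lemmas. The first two are known, and the third is the thresholding step.

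Let $W$ be a standard Brownian motion in $\mathbb R^d$ on $[0,1]$. A *drift* is a progressively measurable process $u$ with $\int_0^1|u_\tau|^2d\tau<\infty$ almost surely. Put

$$X(u)=W_1+\int_0^1u_\tau\,d\tau,\qquad \mathcal E(u)=\exp\Big(-\int_0^1\langle u_\tau,dW_\tau\rangle-\frac12\int_0^1|u_\tau|^2d\tau\Big).$$

LEMMA 7.1. *For every drift $u$ and every $\psi\ge0$, we have $\mathbb E[\mathcal E(u)\psi(X(u))]\le\int\psi\,d\gamma$.*

PROOF. Let $u^j$ equal $u$ until $\int|u|^2$ reaches $j$, and zero afterward. Girsanov's theorem gives equality for $u^j$. Almost surely, $\mathcal E(u^j)=\mathcal E(u)$ and $X(u^j)=X(u)$ for all large $j$. Apply Fatou's lemma. □

LEMMA 7.2 ([13, 17]). *Let $f:\mathbb R^d\to[0,1]$ have $a=\int f\,d\gamma>0$. There is a drift $u$ such that $X(u)$ has law $f\gamma/a$ and*

$$\mathcal E(u)=a/f(X(u))\qquad\text{almost surely}.$$

PROOF. The function $q(\tau,x)=\int f(x+\sqrt{1-\tau}\,z)\,d\gamma(z)$ is positive and smooth on $[0,1)\times\mathbb R^d$, and it solves the backward heat equation. By Doob's transform, Wiener measure reweighted by $f(W_1)/a$ is the law of a weak solution of

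$$d\xi_\tau=dW_\tau+\nabla\log q(\tau,\xi_\tau)\,d\tau,\qquad \xi_0=0.$$

The coefficient is locally Lipschitz for $\tau<1$, so pathwise uniqueness holds. By the Yamada–Watanabe theorem there is a strong solution with this law, driven by the given $W$. Set $u_\tau=\nabla\log q(\tau,\xi_\tau)$. Itô's formula gives

$$\log q(\tau,\xi_\tau)=\log a+\int_0^\tau\langle u,dW\rangle+\frac12\int_0^\tau|u|^2.$$

Since $q\le1$, localization shows that $\mathbb E\int_0^1|u|^2\le2\log(1/a)$. Under Wiener measure, $q(\tau,W_\tau)\to f(W_1)$ almost surely. By absolute continuity, $q(\tau,\xi_\tau)\to f(\xi_1)$ as well. Let $\tau\to1$. □

LEMMA 7.3. *Let $B$ be a bounded polytope with nonempty interior. There is an increasing family of polytopes $(B_t)_{t\ge0}$ with $B_0=B$ such that:*

1. $(1-s)B_0+sB_t\subset B_{st}$ *for $0\le s\le1$;*
2. $\gamma(B_t\setminus B)\le2et$ *whenever $et\le\gamma(B)$;*
3. $\gamma(\mathbb R^d\setminus B_t)\le e^{1-t}$ *for $t\ge1$.*

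PROOF. Use the notation (2.2), with unit normals and one inequality for each facet. Let $G_i(h)$ be the surface integral of the Gaussian density over

$$F_i(h)=B(h)\cap\{x:\langle x,\nu_i\rangle=b_i+h_i\}.$$

For $h\in[0,\infty)^N$, the hyperplanes in (2.2) are distinct, so each meets any other in a set of surface measure zero. Hence $G_i$ is continuous. By Fubini's theorem, $G$ is continuously differentiable with $\partial G/\partial h_i=G_i$. Put $\sigma_i=G_i(0)>0$.

Since $G\le1$, the function

$$h\longmapsto G(h)-e^{-1}\sum_i\sigma_ih_i$$

attains its maximum over $[0,\infty)^N$ at some $h^\star$. Comparison with $h=0$ gives

$$\sum_i\sigma_ih_i^\star\le e. \tag{7.1}$$

Increasing the $i$th coordinate cannot improve the maximum, so $G_i(h^\star)\le\sigma_i/e$. If $h_i^\star=0$, then $F_i(h^\star)\supset F_i(0)$ and $G_i(h^\star)\ge\sigma_i$, a contradiction. Thus every $h_i^\star$ is positive, and the first-order condition is (2.3).

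Set $B_t=B(th^\star)$. The first claim follows from the defining inequalities.

By Prékopa's theorem, $\log G(th^\star)$ is concave in $t$. By (7.1), its slope at zero is at most $e/\gamma(B)$. Therefore $\gamma(B_t)\le\gamma(B)\exp(et/\gamma(B))$. The second claim follows from $e^x\le1+2x$ on $[0,1]$.

For the third claim, write points of the $i$th hyperplane as $z+(b_i+th_i^\star)\nu_i$ with $z\perp\nu_i$. The Gaussian density at this point is log-concave in $(z,t)$, and membership in $B_t$ is a system of linear inequalities in $(z,t)$. Prékopa's theorem shows that $t\mapsto G_i(th^\star)$ is log-concave. It equals $\sigma_i$ at $t=0$ and $\sigma_i/e$ at $t=1$, so

$$G_i(th^\star)\le\sigma_ie^{-t},\qquad t\ge1.$$

Because all the $h_i^\star$ are positive, $B_t$ increases to $\mathbb R^d$. Hence, for $t\ge1$,

$$1-\gamma(B_t)=\int_t^\infty\sum_ih_i^\star G_i(sh^\star)\,ds\le e^{-t}\sum_i\sigma_ih_i^\star\le e^{1-t}.\qquad\square$$

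7.1. *Proof of Theorem 5.1.* We may assume that $a>0$. By continuity of $\omega$ and the bound $\int|f-g|\,d\gamma\le1$, we may also assume that $0<\varepsilon<1$. Define

$$\rho=2\log(e/\varepsilon),\qquad \lambda=(\rho^2/\varepsilon)^{1/3},\qquad \eta=\rho/\lambda=2^{1/3}\omega(\varepsilon). \tag{7.2}$$

Then $\lambda\ge1$, $\varepsilon\le\eta\le2^{1/3}$, $\varepsilon\lambda^2/\rho=\eta$ and $e^{1-\rho/2}=\varepsilon$.

*Step 1: the coupling.* Let $u$ and $v$ be the drifts of Lemma 7.2 for $f$ and $g$, driven by the same Brownian motion. Put

$$X=X(u),\qquad Y=X(v),\qquad D=\int_0^1|u_\tau-v_\tau|^2d\tau,\qquad V=\log\frac{f(X)}{g(Y)}.$$

Almost surely $f(X)$ and $g(Y)$ are positive. For every set $S$,

$$\mathbb E\Big[\frac{a}{f(X)}\mathbf 1_S(X)\Big]\le\gamma(S),\qquad \mathbb E\Big[\frac{a}{g(Y)}\mathbf 1_S(Y)\Big]\le\gamma(S). \tag{7.3}$$

For any real $s$,

$$|(1-s)u+sv|^2=(1-s)|u|^2+s|v|^2-s(1-s)|u-v|^2.$$

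It follows that $\mathcal E((1-s)u+sv)=\mathcal E(u)^{1-s}\mathcal E(v)^s e^{s(1-s)D/2}$. Lemma 7.1 now gives, for every real $s$ and every $\psi\ge0$,

$$\mathbb E\Big[\frac{a}{f(X)}\,e^{sV+s(1-s)D/2}\,\psi\big((1-s)X+sY\big)\Big]\le\int\psi\,d\gamma. \tag{7.4}$$

Take $s=1/2$ and $\psi=H$. By (1.1), $a\,\mathbb Ee^{D/8}\le a+\varepsilon$, and so

$$a\,\mathbb ED\le8\varepsilon. \tag{7.5}$$

*Step 2: a good event.* Define

$$\mathcal D=\{D\le\rho/(2\lambda^2)\},\qquad \mathcal G=\mathcal D\cap\{|V|\le\eta\}.$$

Markov's inequality and (7.5) give $a\,\mathbb P(\mathcal D^c)\le16\varepsilon\lambda^2/\rho=16\eta$.

For $s=-\lambda$ and for $s=1+\lambda$, we have $s(1-s)/2\ge-\lambda^2$. In both cases $e^{s(1-s)D/2}\ge e^{-\rho/2}$ on $\mathcal D$.

Apply (7.4) with $\psi=1$ and $s=-\lambda$. Since $f\le1$, on $\{V<-\eta\}$ we have $(a/f(X))e^{-\lambda V}\ge ae^\rho$. Thus

$$a\,\mathbb P(\mathcal D\cap\{V<-\eta\})\le e^{-\rho/2}.$$

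For $s=1+\lambda$, we have $(a/f(X))e^{sV}=(a/g(Y))e^{\lambda V}$. Since $g\le1$, the same bound holds for $\{V>\eta\}$. Altogether,

$$a\,\mathbb P(\mathcal G^c)\le16\eta+2e^{-\rho/2}\le17\eta. \tag{7.6}$$

*Step 3: crossing a convex boundary.* We claim that every convex set $B$ satisfies

$$\mathbb E\Big[\frac{a}{f(X)}\,\mathbf 1_{\mathcal G}\,\mathbf 1\{Y\in B,\ X\notin B\}\Big]\le8e\eta. \tag{7.7}$$

Suppose first that $\gamma(B)\le2e\eta$. On $\mathcal G$ we have $a/f(X)\le e^\eta a/g(Y)\le4a/g(Y)$, so (7.7) follows from (7.3).

Next let $B$ be a bounded polytope with $\gamma(B)>2e\eta$, and take the family $B_t$ of Lemma 7.3. Put $U=(1+\lambda)X-\lambda Y$, so that

$$X=\frac{\lambda}{1+\lambda}Y+\frac1{1+\lambda}U.$$

If $Y\in B$ and $U\in B_{2\rho}$, then $X\in B_{2\rho/(1+\lambda)}\subset B_{2\eta}$. Consequently,

$$\{Y\in B,\ X\notin B\}\subset\{X\in B_{2\eta}\setminus B\}\cup\{U\notin B_{2\rho}\}.$$

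By (7.3) and the second claim of Lemma 7.3, the first event on the right contributes at most $4e\eta$ to (7.7).

For the second event, use (7.4) with $s=-\lambda$, and let $\psi$ be the indicator of the complement of $B_{2\rho}$. On $\mathcal G$, the exponential factor in (7.4) is at least $e^{-3\rho/2}$. By the third claim of Lemma 7.3, the contribution is at most

$$e^{3\rho/2}e^{1-2\rho}=\varepsilon\le\eta.$$

This proves (7.7) for such polytopes.

Finally, let $B$ be any convex set with $\gamma(B)>2e\eta$. Choose bounded polytopes $B^j\subset B$ that increase and cover the interior of $B$. For large $j$ we have $\gamma(B^j)>2e\eta$, and

$$\{Y\in B^j,\ X\notin B\}\subset\{Y\in B^j,\ X\notin B^j\}.$$

The law of $Y$ gives no mass to the boundary of $B$. Monotone convergence therefore yields (7.7).

*Step 4: integration over levels.* The integrals of $f$ and $g$ agree, so

$$\frac12\int|f-g|\,d\gamma=\int(f-g)_+\,d\gamma=a\,\mathbb E\,\frac{(f(X)-g(X))_+}{f(X)}.$$

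The ratio is at most one. On $\mathcal G$ it is at most

$$(1-e^{-V})_++\frac{(g(Y)-g(X))_+}{f(X)}\le\eta+\frac1{f(X)}\int_0^1\mathbf 1\{g(X)<\ell\le g(Y)\}\,d\ell.$$

Apply (7.7) to each convex set $\{g\ge\ell\}$, and use (7.6) on $\mathcal G^c$. We obtain

$$\frac12\int|f-g|\,d\gamma\le(18+8e)\eta.$$

By (7.2), this is (5.1). □

7.2. *Proof of Theorem 5.2.* The boundary of a convex set is null, so we may assume that $K$ is closed. We may also assume that $\gamma(K)>0$ and $k=\dim E\ge1$. For $y\in E$, let

$$K_y=\{z\in E^\perp:y+z\in K\},\qquad \mu(y)=\gamma(K_y),$$

where $\gamma$ denotes standard Gaussian measure on the relevant subspace. We have $K_{-y}=-K_y$. Thus $\mu$ is even and log-concave, and its maximum is $\mu(0)>0$.

Let $\xi$ be standard Gaussian in $E$, and write $\varepsilon=Z_E(K)$. Then

$$\varepsilon=\mathbb E\big[\mu(\xi)(k-|\xi|^2)\big]=\frac{d}{dh}\,\mathbb E\,\mu(\xi/h)\Big|_{h=1}. \tag{7.8}$$

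Put $\Delta(y)=\mu(y)\log(\mu(0)/\mu(y))\in[0,1]$, with $\Delta(y)=0$ when $\mu(y)=0$. For $h>1$, log-concavity gives

$$\mu(y/h)\ge\mu(y)^{1/h}\mu(0)^{1-1/h}\ge\mu(y)+(1-1/h)\Delta(y).$$

Taking expectations and letting $h\downarrow1$, we get

$$0\le\mathbb E\Delta(\xi)\le\varepsilon. \tag{7.9}$$

The theorem is trivial for $\varepsilon>1$, so assume that $\varepsilon\le1$.

*Step 1: $K$ is almost contained in the cylinder $L_0=E+K_0$.* By convexity, $(K_y+K_{-y})/2\subset K_0$, and in particular $K_y\cap K_{-y}\subset K_0$.

If $\mu(y)\ge\mu(0)/2$, then

$$\mu(0)-\mu(y)\le\mu(0)\log(\mu(0)/\mu(y))\le2\Delta(y).$$

Theorem 5.1, applied to the indicators of $K_y$, $K_{-y}$ and $K_0$, gives

$$\gamma(K_y\setminus K_0)\le\gamma(K_y\setminus K_{-y})\le C\omega(\Delta(y)).$$

If $\mu(y)<\mu(0)/2$, then $\gamma(K_y\setminus K_0)\le\mu(y)\le\Delta(y)/\log2$, so the same final bound holds. Jensen's inequality and (7.9) yield

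$$\gamma(K\setminus L_0)\le C\omega(\varepsilon). \tag{7.12}$$

*Step 2: $K$ almost fills $L_0$, or is almost empty.* We use the Poincaré inequality for convex influences from [6], a consequence of the $S$-inequality of Latała and Oleszkiewicz [16]. It states that every symmetric convex $S\subset E$ satisfies

$$\mathbb E\big[\mathbf 1_S(\xi)(k-|\xi|^2)\big]\ge c\,\gamma(S)(1-\gamma(S)),$$

where $c>0$ is universal.

Apply it to the level sets $S_\ell=\{\mu\ge\ell\}$ and integrate over $\ell$. By (7.8),

$$\varepsilon\ge c\int_0^{\mu(0)}\gamma(S_\ell)(1-\gamma(S_\ell))\,d\ell.$$

Hence there is an $\ell\in[\mu(0)/4,\mu(0)/2]$ for which $p=\gamma(S_\ell)$ satisfies $\mu(0)p(1-p)\le C\varepsilon$.

Suppose that $p<1/2$. Outside $S_\ell$ we have $\mu\le\Delta/\log2$, so

$$\gamma(K)\le\mu(0)p+\varepsilon/\log2\le C\varepsilon.$$

In this case take $L=\varnothing$.

Suppose that $p\ge1/2$. On $S_\ell$ we have $\mu(0)-\mu\le4\Delta$, so

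$$\gamma(L_0)-\gamma(K)=\mathbb E[\mu(0)-\mu(\xi)]\le4\varepsilon+\mu(0)(1-p)\le C\varepsilon.$$

Take $L=L_0$. By Step 1,

$$\gamma(K\triangle L_0)=\gamma(L_0)-\gamma(K)+2\gamma(K\setminus L_0)\le C\omega(\varepsilon).\qquad\square$$

PROOF OF COROLLARY 5.3. Let $T$ denote conditional expectation given $X_{E^\perp}$. If $L$ is invariant under translation by $E$, then $T\mathbf 1_L=\mathbf 1_L$, and so $\|\mathbf 1_K-T\mathbf 1_K\|_1\le2\gamma(K\triangle L)$.

Write $m=\int_0^1\mathbf 1_{K^\ell}\,d\ell$, where the sets $K^\ell=\{m\ge\ell\}$ are symmetric and convex. By (7.9), each $Z_E(K^\ell)$ is nonnegative. Theorem 5.2 and Jensen's inequality give

$$\|m-Tm\|_1\le C\int_0^1\omega(Z_E(K^\ell))\,d\ell\le C\omega(Z_E(m)).$$

For the second part, the summands in (3.2) have mean $Z_j$ and universally bounded subexponential norm. Bernstein's inequality and a union bound show that $\max_j|\widehat Z_j-Z_j|\le\theta/2$ with probability at least $1-\alpha$.

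On this event $\widehat R\subset R$, because $Z_j=0$ for $j\notin R$. Also $Z_j\le3\theta/2$ for every $j\notin\widehat R$. The subspace $E$ spanned by the discarded coordinates thus has $Z_E(m)\le3r\theta/2$. Apply (5.3). □

## REFERENCES

[1] Ball, K. and Böröczky, K. J. (2010). Stability of the Prékopa–Leindler inequality. *Mathematika* **56**.

[2] Borell, C. (2000). Diffusion equations and geometric inequalities. *Potential Anal.* **12**.

[3] Böröczky, K. J. and De, A. (2021). Stability of the Prékopa–Leindler inequality for log-concave functions. *Adv. Math.* **386**.

[4] Böröczky, K. J., Figalli, A. and Ramos, J. P. G. A quantitative stability result for the Prékopa–Leindler inequality for arbitrary measurable functions. *Ann. Inst. H. Poincaré Anal. Non Linéaire*.

[5] Courtade, T. A. and Fathi, M. (2020). Stability of the Bakry–Émery theorem on $\mathbb R^n$. *J. Funct. Anal.* **279**.

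[6] De, A., Nadimpalli, S. and Servedio, R. A. (2022). Convex influences. In *Innovations in Theoretical Computer Science*. arXiv:2109.03107.

[7] Dubuc, S. (1977). Critères de convexité et inégalités intégrales. *Ann. Inst. Fourier* **27**.

[8] Ehrhard, A. (1983). Symétrisation dans l'espace de Gauss. *Math. Scand.* **53**.

[9] Eldan, R. and Klartag, B. (2014). Dimensionality and the stability of the Brunn–Minkowski inequality. *Ann. Sc. Norm. Super. Pisa* **13**.

[10] Eldan, R. and Mikulincer, D. (2020). Stability of the Shannon–Stam inequality via the Föllmer process. *Probab. Theory Related Fields* **177**.

[11] Figalli, A., Maggi, F. and Pratelli, A. (2009). A refined Brunn–Minkowski inequality for convex sets. *Ann. Inst. H. Poincaré Anal. Non Linéaire* **26**.

[12] Figalli, A., van Hintum, P. and Tiba, M. (2025). Sharp quantitative stability for the Prékopa–Leindler and Borell–Brascamp–Lieb inequalities. Preprint.

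[13] Föllmer, H. (1985). An entropy approach to the time reversal of diffusion processes. In *Stochastic Differential Systems*. Springer.

[14] Huang, Y., Xi, D. and Zhao, Y. (2021). The Minkowski problem in Gaussian probability space. *Adv. Math.* **385**.

[15] Lafferty, J. and Wasserman, L. (2008). Rodeo: Sparse, greedy nonparametric regression. *Ann. Statist.* **36**.

[16] Latała, R. and Oleszkiewicz, K. (1999). Gaussian measures of dilatations of convex symmetric sets. *Ann. Probab.* **27**.

[17] Lehec, J. (2013). Representation formula for the entropy and functional inequalities. *Ann. Inst. H. Poincaré Probab. Statist.* **49**.

[18] Mossel, E. and Neeman, J. (2015). Robust dimension free isoperimetry in Gaussian space. *Ann. Probab.* **43**.

[19] Nazarov, F. (2003). On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. In *Geometric Aspects of Functional Analysis*. Springer.

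[20] Prékopa, A. (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* **34**.

[21] Vempala, S. (2010). Learning convex concepts from Gaussian distributions with PCA. In *Foundations of Computer Science*.
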